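\documentclass[preprint,12pt]{elsarticle}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sph}{\mathbb{S}^{d-1}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Ob}{\overline{\Omega}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\begin{frontmatter}

\title{Exponential Mixing by Tangential Boundary Control of Stokes Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how well a passive scalar can be mixed in a closed vessel when an unsteady Stokes flow is driven only by a tangential stress in the Navier slip condition. The vessel is any smooth bounded domain in two or three dimensions. We prove that finitely many actuators of arbitrarily small amplitude, placed on an arbitrarily small part of the wall, mix exponentially fast. A single control works for all initial scalars and all diffusivities $\epsilon\in[0,1]$. For $\epsilon=0$ we also show that, at any time $T>0$, the closure of the reachable set consists exactly of the rearrangements of the initial scalar. Finally, when the whole wall is actuated, the optimal mixing problem with control weight $\gamma$ has a minimum comparable to $(\gamma/T)\log^2(T/\gamma)$, provided that $1\le\log(T/\gamma)\le cT$. The main tool is a contraction estimate in a negative Sobolev norm with a weight that is singular at the wall.
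\end{abstract}

\end{frontmatter}

\section{Introduction}

Let $\Omega\subset\R^d$, $d=2,3$, be a bounded connected open set with $C^\infty$ boundary $\Gamma$, and let $\Gamma_c$ be a nonempty open subset of $\Gamma$. A viscous fluid fills $\Omega$, carries a scalar $\theta$, and is stirred by a tangential stress $g$ supported in $\Gamma_c$. The model reads
\begin{align}
&\partial_t\theta-\epsilon\Delta\theta+v\cdot\nabla\theta=0,\label{scalar}\\
&\partial_tv-\Delta v+\nabla p=0,\qquad \nabla\cdot v=0,\label{stokes}
\end{align}
with the boundary and initial conditions
\begin{align}
&v\cdot n=0,\qquad kv+(2\mathbb{D}(v)n)_{\rm tan}=g,\qquad \epsilon\,\partial_n\theta=0\quad\text{on }\Gamma,\label{bc}\\
&(\theta(0),v(0))=(\theta_0,v_0).\label{ini}
\end{align}
Here $n$ is the outer normal, $\mathbb{D}(v)$ is the symmetric gradient, $k>0$ is the friction coefficient, and $\epsilon\in[0,1]$ is the diffusivity.

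We write $(\cdot,\cdot)$ and $\langle\cdot,\cdot\rangle$ for the $L^2$ pairings on $\Omega$ and $\Gamma$, and $\|\cdot\|$ for the norm of $L^2(\Omega)$. Mixing is measured by the norm $\|\cdot\|_{-1}$ of $(H^1(\Omega))'$. Let $V^s_n(\Omega)$ be the space of divergence-free $H^s$ fields tangent to $\Gamma$. We assume throughout that $v_0\in V^1_n(\Omega)$. For $\epsilon=0$ and $\Gamma_c=\Gamma$, Hu \cite{Hu18,Hu20} introduced the problem of minimizing
\[
J(g)=\frac12\|\theta(T)\|_{-1}^2+\frac\gamma2\|g\|_{U}^2\qquad (P)
\]
over the space $U$ of tangential fields in $L^2((0,T)\times\Gamma)$.

Existence of minimizers, an optimality system, and uniqueness for $d=2$ and large $\gamma$ are obtained in \cite{Hu20}. Related theories cover Navier--Stokes and second-grade fluids \cite{HW,Kinra}, and optimal controls have been computed in \cite{ZHW}. Nearly exponential decay is seen numerically when a few prescribed flows are combined optimally \cite{HLZZ}. These works do not determine how small the mix-norm can be made by acting on the wall, how fast, or at what cost.

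Exponential mixing is known in other settings. If the velocity may be prescribed everywhere, there are deterministic constructions \cite{ACM,EZ,YZ} and smooth random ones on closed manifolds \cite{BCG,DKK}. For fluid equations on the torus with random body forces it was proved in \cite{BBP1,CR}, and uniformly in the diffusivity in \cite{BBP2}. These results on random flows concern domains without walls, and a wall can destroy exponential decay \cite{Gou}. In control theory, relaxation enhancement by body forces on the torus is studied in \cite{KNRT}. The Lagrangian controllability theorems of \cite{GH1,GH2,LSZ} move one patch of fluid, and their controls let fluid cross the boundary.

\subsection{Main results and approach}

We answer the three questions above as follows.

\emph{How small.} For $\epsilon=0$ and any $\Gamma_c$ and $T>0$, the state $\theta(T)$ can be brought arbitrarily close in $L^2$ to any rearrangement of $\theta_0$ (Theorem~\ref{thm:reach}). In particular it can be mixed to any accuracy.

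\emph{How fast.} For any $\Gamma_c$ there is a smooth control of arbitrarily small amplitude, with finitely many spatial profiles, such that
\begin{equation}\label{intro:mix}
\|\theta(t)\|_{-1}\le Ce^{-ct}\|\theta_0\|_{H^1}
\end{equation}
for all $t\ge0$, all $\theta_0$ of mean zero and all $\epsilon\in[0,1]$ (Theorem~\ref{thm:mix}). This is our main result. For $\epsilon=0$, no bounded control mixes faster than exponentially.

\emph{At what cost.} For bounded $\theta_0\ne0$ of mean zero, the value of $(P)$ satisfies
\[
\min_UJ\asymp\frac\gamma T\log^2\frac T\gamma\qquad\text{when }1\le\log\frac T\gamma\le cT
\]
(Theorem~\ref{thm:cost}).

To prove \eqref{intro:mix} we apply pulses chosen at random from a finite list. On a closed manifold, random maps that expand covectors on average contract high frequencies in $H^{-s}$ for small $s>0$. This principle and its pseudodifferential proof are due to Bedrossian, Flynn and Punshon-Smith \cite{BFP} and to DeWitt and Dolgopyat \cite{DD}. Agresti, Cooperman and Flynn \cite{ACF} showed that contraction in $H^{-s}$ survives perturbations, including diffusion.

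At a wall the expansion hypothesis fails. A thin layer along $\Gamma$ thickens on average, so the conormal covector shrinks. The same effect, however, drives the layer away from $\Gamma$. We exploit this by inserting a negative power of the distance to $\Gamma$ in the norm. The second ingredient is that a rapidly varying tangential stress acts on the bulk like a flux through the wall. This gives access to potential flows, and hence to Runge approximation as used in \cite{GH1}.

Section~\ref{sec:pre} collects standard facts. Section~\ref{sec:pot} produces the potential flows, and Section~\ref{sec:reach} identifies the reachable set. The weighted contraction estimate is proved in Section~\ref{sec:contr}, and the pulses are constructed in Section~\ref{sec:pulse}. Exponential mixing is established in Section~\ref{sec:mix}, and the value of $(P)$ is estimated in Section~\ref{sec:cost}.

The letters $C$ and $c$ stand for positive constants that may change from line to line.

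\section{Preliminary}\label{sec:pre}

Let $\cX$ be the space of smooth divergence-free fields on $\Ob$ tangent to $\Gamma$. It is closed under the bracket $[X,Y]=(X\cdot\nabla)Y-(Y\cdot\nabla)X$. The flow $\exp(tX)$ of $X\in\cX$ lies in the group $\cD$ of smooth volume-preserving diffeomorphisms of $\Ob$. Let $\cG$ be the space of smooth tangential fields with compact support in $\Gamma_c$. When complex fields are used, all pairings are extended bilinearly.

The form $a_0(v,\psi)=2(\mathbb{D}v,\mathbb{D}\psi)+k\langle v,\psi\rangle$ is coercive on $V^1_n(\Omega)$ and defines the positive self-adjoint Stokes operator $A$ (cf.~\cite[Section~2]{Hu20}). For $u,\psi\in\cX$,
\begin{equation}\label{green}
a_0(u,\psi)=-(\Delta u,\psi)+\langle ku+2\mathbb{D}(u)n,\psi\rangle .
\end{equation}
For $\lambda\in i\R$ and $g\in\cG$, define $N_\lambda g\in V^1_n(\Omega)$ by
\[
\lambda(N_\lambda g,\psi)+a_0(N_\lambda g,\psi)=\langle g,\psi\rangle,\qquad\psi\in V^1_n(\Omega).
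\]
By elliptic regularity (cf.~\cite{ADN,BdV}), $N_\lambda g$ and $\partial_\lambda N_\lambda g=-(\lambda+A)^{-1}N_\lambda g$ are smooth on $\Ob$, and each of their $C^j$ norms grows at most polynomially in $|\lambda|$. The response from rest to the control $b(t)g$, with $b\in C_c^\infty(0,\infty)$, is
\begin{equation}\label{fourier}
v(t)=\frac1{2\pi}\int_\R\hat b(\sigma)e^{i\sigma t}N_{i\sigma}g\,d\sigma .
\end{equation}
By analytic smoothing and Sobolev embedding, the free motion satisfies
\begin{equation}\label{free}
\int_0^1\|e^{-tA}v_0\|_{C^1}dt<\infty,\qquad \|e^{-tA}v_0\|_{C^j}\le C_je^{-ct}\|v_0\|\quad(t\ge1).
\end{equation}

Let $S_\epsilon(t,t')$ be the solution operator of \eqref{scalar}, and suppose that $\Lambda=\int_{t'}^t\|\nabla v\|_{L^\infty}<\infty$. It preserves the mean and has norm at most one on $L^2$ and $L^\infty$. Testing with $-\Delta\theta$ and using duality shows that its norms on $H^1$ and $(H^1)'$ are at most $e^\Lambda$. Together with the energy identity this gives
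\begin{equation}\label{smooth}
\|S_\epsilon(t'+1,t')\|_{L^2\to H^1}\le Ce^\Lambda\epsilon^{-1/2}.
\end{equation}
For two solutions with the same datum and diffusivities $\epsilon>0$ and $\epsilon'\ge0$, the energy estimate gives $\|\theta_\epsilon-\theta_{\epsilon'}\|^2\le\frac{|\epsilon-\epsilon'|^2}{2\epsilon}\int_{t'}^t\|\nabla\theta_{\epsilon'}\|^2$. Hence
\begin{equation}\label{epsdiff}
\|S_\epsilon-S_{\epsilon'}\|_{L^2\to L^2}\le\frac{|\epsilon-\epsilon'|}{2\sqrt{\epsilon\epsilon'}},\qquad
\|S_\epsilon-S_0\|_{H^1\to L^2}\le\sqrt{\epsilon(t-t')}\,e^\Lambda .
\end{equation}
The second bound is the convergence estimate of \cite{Hu20}.

Fix $\varrho\in C^\infty(\Ob)$, positive in $\Omega$ and equal to the distance to $\Gamma$ near $\Gamma$. For $\phi\in\cD$, the ratio
\[
m_\phi=\varrho\circ\phi/\varrho
\]
is smooth and positive on $\Ob$. On $\Gamma$ it is the reciprocal of the Jacobian of $\phi|_\Gamma$. Similarly, for $X\in\cX$ the function $X\cdot\nabla\varrho/\varrho$ is smooth and equals $-\dv_\Gamma X$ on $\Gamma$.

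Given exponents
\begin{equation}\label{exponents}
0<s<\alpha<\beta<\tfrac12,\qquad\alpha=\beta(1-s),
\end{equation}
we extend functions by zero and define the weighted mix-norm
\[
\|\theta\|_*=\|\varrho^{-\alpha}\theta\|_{H^{-s}(\R^d)},\qquad\theta\in L^\infty(\Omega).
\]
Since $s<1/2$, the $H^{-s}(\R^d)$ norm of a zero extension is equivalent to the norm of $(H^s(\Omega))'=[L^2(\Omega),H^{-1}(\Omega)]_s$, where $H^{-1}=(H^1_0)'$ (cf.~\cite[Chapter~1]{LM}). The function $\varrho^\alpha$ is H\"older continuous of order $\alpha>s$, so it is a multiplier on $H^s(\Omega)$. Thus
\begin{equation}\label{star}
|(\theta,f)|\le C\|\theta\|_*\|f\|_{H^s},\qquad c\|\theta\|_{-1}\le\|\theta\|_*\le C\|\theta\|_{L^\infty}.
\end{equation}
By Hardy's inequality, multiplication by $\varrho^{it}$ has norm $O(1+|t|)$ on $H^1_0$ and $H^{-1}$. Complex interpolation, applied to $z\mapsto e^{(z-s)^2}\varrho^{-\beta(1-z)}\theta$, therefore yields
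\begin{equation}\label{interp}
\|\theta\|_*\le C\|\varrho^{-\beta}\theta\|^{1-s}\|\theta\|_{H^{-1}(\Omega)}^{s}.
\end{equation}

\section{Potential Flows Generated by Tangential Inputs}\label{sec:pot}

For $g\in\cG$, let $q_g$ be the harmonic function of mean zero with $\partial_nq_g=\dv_\Gamma g$.

\begin{lemma}\label{lem:hf}
As $\lambda\to\infty$ in $i\R$, the fields $\lambda N_\lambda g$ converge to $\nabla q_g$ in $C^\infty_{\rm loc}(\Omega)$. Their traces converge to that of $\nabla q_g$ in $C^\infty_{\rm loc}(\Gamma\setminus\supp g)$.
\end{lemma}

\begin{proof}
Let $|\lambda|\ge1$ and $\kappa=\sqrt\lambda$, with $\re\kappa=|\kappa|/\sqrt2$. Put
\[
\mathfrak a(u,\psi)=(u,\psi)+\kappa^{-2}a_0(u,\psi),\qquad\|\psi\|_\kappa^2=\|\psi\|^2+|\kappa|^{-2}\|\nabla\psi\|^2 .
\]
Then $u=\lambda N_\lambda g$ solves $\mathfrak a(u,\psi)=\langle g,\psi\rangle$. Coercivity and the trace inequality give
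\begin{equation}\label{coer}
|\mathfrak a(\psi,\bar\psi)|\ge c\|\psi\|_\kappa^2,\qquad\|\psi\|_{L^2(\Gamma)}\le C|\kappa|^{1/2}\|\psi\|_\kappa .
\end{equation}

Step 1: An approximate solution. In a collar of $\Gamma$ set $n=-\nabla\varrho$, extend $g$ constantly along normals, and cut it off in $\varrho$. Let $M=g\otimes n-n\otimes g$ and
\[
B=\dv(e^{-\kappa\varrho}M)=e^{-\kappa\varrho}(\kappa g+\dv M).
\]
Since $M$ is antisymmetric, $\dv B=0$. Also $\langle n\cdot\dv M,f\rangle=(\dv M,\nabla f)=\langle g,\nabla f\rangle$ for smooth $f$, so $B\cdot n=-\dv_\Gamma g$. Thus $u^0=B+\nabla q_g$ belongs to $\cX$.

The terms of order $\kappa$ cancel in $B-\kappa^{-2}\Delta B$, and $2\mathbb{D}(B)n=\kappa^2g+O(|\kappa|)$ on $\Gamma$. By \eqref{green},
\begin{align}
F(\psi)&:=\mathfrak a(u^0,\psi)-\langle g,\psi\rangle\nonumber\\
&=(e^{-\kappa\varrho}F_0,\psi)+\kappa^{-1}\langle F_1,\psi\rangle+\kappa^{-2}\langle F_2,\psi\rangle .\label{resid}
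\end{align}
The fields $F_i$ are bounded in every $C^j$ uniformly in $\kappa$, and $F_0,F_1$ are supported in $\supp M$. Hence $|F(\psi)|\le C|\kappa|^{-1/2}\|\psi\|_\kappa$. The remainder $r=u-u^0$ solves $\mathfrak a(r,\psi)=-F(\psi)$, so $\|r\|_\kappa\le C|\kappa|^{-1/2}$.

Step 2: Tangential derivatives. Let $L_Z=[Z,\cdot\,]$ for $Z\in\cX$, and let $L^j$ denote any product of $j$ such operators. Call a bilinear form admissible if it equals
\[
(C_0r,\psi)+\kappa^{-2}\big(C_1(r,\nabla r),(\psi,\nabla\psi)\big)+\kappa^{-2}\langle C_2r,\psi\rangle
\]
with smooth matrices $C_i$ independent of $\kappa$. Such a form is bounded by $C\|r\|_\kappa\|\psi\|_\kappa$. If $\mathfrak b$ is admissible, then so is $\mathfrak b(L_Zr,\psi)+\mathfrak b(r,L_Z\psi)$, because $Z\cdot\nabla$ can be integrated by parts on $\Omega$ and on $\Gamma$ without boundary terms. By induction,
\[
\mathfrak a(L^jr,\psi)=\pm F(L^j\psi)+\sum_{i<j}\mathfrak b(L^ir,\psi),
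\]
with a finite sum of admissible forms.

Since $Z\cdot\nabla\varrho$ is a smooth multiple of $\varrho$, integrating by parts in $F(L^j\psi)$ only inserts powers of $\kappa\varrho$ in front of $e^{-\kappa\varrho}$. So $|F(L^j\psi)|\le C|\kappa|^{-1/2}\|\psi\|_\kappa$, and inductively $\|L^jr\|_\kappa\le C|\kappa|^{-1/2}$. The fields of $\cX$ span $\R^d$ at interior points. They span $T_x\Gamma$ at boundary points, as the fields $\dv(\varrho M)$ show. Therefore $r\to0$ in $C^\infty_{\rm loc}(\Omega)$, and by \eqref{coer} the trace of $r$ is bounded in every $H^j(\Gamma)$.

Step 3: The limit of the trace. Let $\tilde g$ be a smooth tangential field whose support is disjoint from $\supp g$, and define $\tilde u,\tilde u^0,\tilde r$ accordingly. By symmetry of $\mathfrak a$,
\[
\langle\tilde g,r\rangle=\mathfrak a(\tilde u,r)=-F(\tilde u^0)+\mathfrak a(\tilde r,r).
\]
The last term is $O(|\kappa|^{-1})$. So is $F(\tilde u^0)$ by \eqref{resid}, because $\tilde u^0=\nabla q_{\tilde g}$ on $\supp M$ and $\tilde u^0=O(|\kappa|)$ everywhere. Thus the trace of $r$ tends to zero weakly off $\supp g$. The bounds of Step 2 make this convergence smooth.
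\end{proof}

\begin{lemma}\label{lem:runge}
Let $\Gamma'\subset\Gamma_c$ be an open coordinate disc (an arc if $d=2$). Let $\mathcal Q$ consist of the functions $q_g+\text{const}$ with $\supp g\subset\Gamma'$.

(i) Let $K\subset\Omega$ be a finite union of disjoint closed cubes. Every function harmonic near $K$ is a limit in $C^j(K)$ of elements of $\mathcal Q$, for every $j$.

(ii) If $x\in\Gamma\setminus\overline{\Gamma'}$, the restrictions $q|_\Gamma$, $q\in\mathcal Q$, realize every finite jet at $x$.
\end{lemma}

\begin{proof}
Every function in $C_c^\infty(\Gamma')$ of mean zero has the form $\dv_\Gamma g$ with $\supp g\subset\Gamma'$.

For (i), let $\ell$ be a distribution supported in $K$ that annihilates $\mathcal Q$. Since $\ell(1)=0$, we can solve $\Delta z=\ell$, $\partial_nz=0$. Green's formula gives $\langle z,\partial_nq\rangle=0$ for $q\in\mathcal Q$. So $z$ is constant on $\Gamma'$, and we normalize this constant to zero. Then $z$ has zero Cauchy data on $\Gamma'$ and vanishes in the connected set $\Omega\setminus K$. Hence $\ell=\Delta z$ annihilates all functions harmonic near $K$, and the Hahn--Banach theorem applies.

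For (ii), let $\ell$ be a distribution on $\Gamma$ supported at $x$ that annihilates $\mathcal Q$. The harmonic function with Neumann data $\ell$ is again constant on $\Gamma'$, hence constant in $\Omega$. So $\ell=0$.
\end{proof}

\section{Approximate Controllability in Arbitrary Time}\label{sec:reach}

A rearrangement of $\theta_0$ is a function on $\Omega$ with the same distribution as $\theta_0$.

\begin{thm}\label{thm:reach}
Let $\epsilon=0$, $T>0$ and $\theta_0\in L^\infty(\Omega)$. The $L^2$ closure of the set of states $\theta(T)$ produced by tangential controls $g\in C_c^\infty((0,T)\times\Gamma_c)$ is the set of rearrangements of $\theta_0$. In particular, if $\theta_0$ has mean zero, then $\inf_g\|\theta(T)\|_{-1}=0$.
\end{thm}

\begin{proof}
Every $\theta(T)$ is a rearrangement, and the rearrangements form a closed set. Conversely, let $\theta_\sharp$ be a rearrangement, and let $\theta_\flat$ be the state at time $T$ for $g=0$.

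Step 1: Reduction to a motion of cubes, in the spirit of \cite{Lax}. Take a face-connected family $Q_1,\dots,Q_P\subset\Omega$ of cubes of a fine grid, covering all but a small part of $\Omega$. The cell averages approximate $\theta_\flat$ and $\theta_\sharp$ in $L^2$. Monotone rearrangement is an $L^2$ contraction. So, sorting the two lists of averages, we find a permutation of the cubes that carries the first step function close to the second.

Shrink each $Q_i$ slightly to a concentric cube $Q_i'$. Fill almost all of each $Q_i'$, $i\ge2$, with the same array of disjoint closed cubes, much smaller than the width of $Q_i\setminus Q_i'$. Leave $Q_1'$ empty. The array in a full cell can be transferred to an empty cell, one small cube at a time. Starting with the top layer, lift the cube out, carry it through the corridors $Q_i\setminus Q_i'$, and insert it from below. Repeated transfers to the empty cell realize any placement of the arrays.

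We obtain disjoint moving cubes $K_l+c_l(\sigma)\subset\Omega$, $0\le\sigma\le1$, with $c_l(0)=0$ and $c_l'\in C_c^\infty(0,1)$. They perform the permutation outside a set of small measure.

Step 2: A potential flow following this motion. Choose $r>0$ such that the cubes enlarged by $2r$ stay disjoint and inside $\Omega$. Let $0<\eta<r/3$. For each $\sigma_0$, Lemma~\ref{lem:runge}(i) gives $q\in\mathcal Q$ with $|\nabla q-c_l'(\sigma_0)|<\eta$ on the $l$th enlarged cube, for all $l$. For $\sigma_0$ near $0$ or $1$ we take $q=0$. A partition of unity in $\sigma$ then gives finitely many $b_j\in C_c^\infty(0,1)$ and $g_j\in\cG$ such that
\[
\Big|\sum_jb_j(\sigma)\nabla q_{g_j}-c_l'(\sigma)\Big|<2\eta\quad\text{within distance $r$ of }K_l+c_l(\sigma).
\]

Step 3: The control. For small $\tau$, write $t=T-\tau+\tau\sigma$ and set $g=\tau^{-2}\sum_jb_j'(\sigma)g_j$. By \eqref{fourier},
\[
\tau v(t)=\tau e^{-tA}v_0+\frac1{2\pi}\sum_j\int_\R\hat b_j(\omega)e^{i\omega\sigma}\,\frac{i\omega}\tau N_{i\omega/\tau}g_j\,d\omega .
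\]
By Lemma~\ref{lem:hf} and dominated convergence, this tends to $\sum_jb_j(\sigma)\nabla q_{g_j}$ as $\tau\to0$, uniformly in $\sigma\in[0,1]$ and on compact subsets of $\Omega$. So for small $\tau$, a particle located at $x\in K_l$ at time $T-\tau$ stays within $3\eta$ of $x+c_l(\sigma)$.

The flow preserves volume. Hence the image of $K_l$ differs from $K_l+c_l(1)$ by a set whose measure tends to zero with $\eta$. Since $\theta(T-\tau)\to\theta_\flat$ in $L^2$, the state $\theta(T)$ can be made arbitrarily close to $\theta_\sharp$.

For the last assertion, divide $\Omega$ into sets of small diameter, and place on each a function with the same normalized distribution as $\theta_0$. These rearrangements converge weakly to the mean of $\theta_0$.
\end{proof}

\section{Contraction of the Weighted Mix-Norm}\label{sec:contr}

This section does not use the Stokes equations. We say that a set of vectors positively spans a space if its nonnegative combinations fill that space.

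\begin{definition}\label{def:stir}
A family of fields $X\in\cX$ is \emph{stirring} if the following hold.

(S1) For every $x\in\Omega$, the vectors $X(x)$ positively span $\R^d$.

(S2) For every $x\in\Gamma$, the pairs $(X(x),\dv_\Gamma X(x))$ positively span $T_x\Gamma\times\R$.

(S3) There is $x_0\in\Omega$ such that, for every $\xi\in\Sph$, the pairs $(X(x_0),DX(x_0)^T\xi)$ span $\R^d\times\R^d$.
\end{definition}

Every stirring family contains a finite one. Indeed, spanning and positive spanning are open conditions, so finitely many members satisfy (S2) and (S3). Since $X\cdot\nabla\varrho/\varrho=-\dv_\Gamma X$ on $\Gamma$, these members satisfy (S1) near $\Gamma$. The rest of $\Omega$ is compact.

Fix a finite stirring family $\{X_i\}$. Let $\phi$ be the random map that equals the identity with probability $1/2$, and otherwise equals $\exp(tX_i)$ with $i$ and $t\in[0,1]$ uniform. Let $\Phi_j$ be the composition of $j$ independent copies of $\phi$. The group $\cD$ acts on $\Sigma=\Ob\times\Sph$ by
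\[
(x,\xi)\mapsto\Big(\phi(x),\frac{D\phi(x)^{-T}\xi}{|D\phi(x)^{-T}\xi|}\Big).
\]
The functions
\[
c_1(\phi,x,\xi)=\log|D\phi(x)^{-T}\xi|,\qquad c_2(\phi,x)=\log m_\phi(x)
\]
are continuous on $\Sigma$ and additive under composition.

We shall use the following elementary fact. If $z,z'$ have the same law, $u$ is measurable, and $(u(z')-u(z))^+$ is integrable, then
\begin{equation}\label{cob}
\E\big(u(z')-u(z)\big)=0 .
\end{equation}
To see this, truncate $u$ and apply monotone convergence to the positive and negative parts of the difference. The next lemma is a form of the entropy argument of Furstenberg and Baxendale \cite{Bax,Fur}.

\begin{lemma}\label{lem:entropy}
Every stationary probability measure $\nu$ on $\Omega\times\Sph$ satisfies $\int\E c_1\,d\nu>0$. Every stationary probability measure $\nu$ on $\Gamma$ satisfies $\int\E c_2\,d\nu>0$.
\end{lemma}

\begin{proof}
Let $\mathcal M$ be either manifold, $Y_i$ the field induced on it by $X_i$, and $\mathcal J_\phi$ the Jacobian of the action. In the two cases $\log\mathcal J_\phi$ equals $-d\,c_1$ and $-c_2$. We must show that $\int\E\log\mathcal J_\phi\,d\nu<0$.

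Step 1: Call $z\in\mathcal M$ regular if the pairs $(Y_i(z),\dv Y_i(z))$ span $T_z\mathcal M\times\R$. The regular set is open. We claim that it is reached with positive probability from every point. On $\Gamma$ all points are regular by (S2). On $\Omega\times\Sph$,
\[
Y_i=\big(X_i,\,-DX_i^T\xi+(\xi\cdot DX_i\xi)\xi\big),\qquad\dv Y_i=d\,\xi\cdot DX_i\xi .
\]
So by (S3) all points $(x,\xi)$ with $x$ near $x_0$ are regular. Let $F$ be the closure in $\Omega$ of the set reachable from a given $x$ by forward flows. If $F\ne\Omega$, some closed ball in $\Omega$ meets $F$, but only along its boundary. By (S1), some $X_i$ points into the ball at a contact point. This contradicts the forward invariance of $F$ and proves the claim.

Step 2: The measure $\nu$ is absolutely continuous. The transition operator preserves absolute continuity and mass, so the singular part $\nu_s$ is stationary. If $Z$ is a null set carrying $\nu_s$, then the chain started at $\nu_s$-almost any point stays in $Z$ almost surely. But from a regular point, composing $\dim\mathcal M$ flows with independent directions gives a local diffeomorphism of the times. By Step 1, some transition probability from each point therefore has a nonzero absolutely continuous part. Hence $\nu_s=0$.

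Step 3: Write $d\nu=f\,dz$ and $R=\mathcal J_\phi(z)f(\phi z)/f(z)$. Then $R>0$ almost surely by stationarity, and $\int R\,d\nu\le1$. Since $\log\mathcal J_\phi$ is bounded, \eqref{cob} applies to $u=\log f$ and gives
\[
\int\E\log\mathcal J_\phi\,d\nu=\int\E\log R\,d\nu\le\int\E(R-1)\,d\nu\le0 .
\]
Equality forces $R=1$ almost surely, so that $\nu$ is invariant under all the flows. Then $Y_if+f\dv Y_i=0$ in distributions. Near a regular point there are smooth functions $a_i$ with $\sum a_iY_i=0$ and $\sum a_i\dv Y_i=1$. Thus $f=0$ on the regular set. This is impossible, because a stationary measure charges that set by Step 1.
\end{proof}

\begin{thm}\label{thm:contr}
Let $\{X_i\}$ be a finite stirring family. There are exponents as in \eqref{exponents}, an integer $j_*$, maps $\phi_1,\dots,\phi_M$, probabilities $p_1,\dots,p_M$, and constants $\eta_0,r_0,C>0$ with the following properties. Each $\phi_l$ is a composition of $j_*$ maps $\exp(tX_i)$ with $t\in[0,1]$. Whenever $\psi_l\in\cD$ and $\|\psi_l-\phi_l\|_{C^2}\le\eta_0$,
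\begin{align}
\sum_lp_l\|\theta\circ\psi_l^{-1}\|_*^2&\le\frac12\|\theta\|_*^2+C\Big|\int_\Omega\theta\,dx\Big|^2,&&\theta\in L^\infty(\Omega),\label{contr}\\
\sum_lp_l\,\varrho(\psi_l(x))^{-2\beta}&\le\frac12\varrho(x)^{-2\beta},&&0<\varrho(x)\le r_0 .\label{escape}
\end{align}
\end{thm}

\begin{proof}
Step 1: Uniform expansion. The stationary probability measures on $\Gamma\times\Sph$ form a compact set. By Lemma~\ref{lem:entropy}, $\int\E c_2\,d\nu$ has a positive lower bound on this set. Since $c_1$ is bounded, we can choose $b\ge2$ so that $c_3=c_1+bc_2$ has positive mean for all these measures.

For a stationary measure on $\Omega\times\Sph$, the mean of $c_2$ vanishes by \eqref{cob} with $u=\log\varrho$. So the mean of $c_3$ is positive by Lemma~\ref{lem:entropy}. Both pieces of $\Sigma$ are invariant. Hence $\int\E c_3\,d\nu>0$ for every stationary probability measure on $\Sigma$.

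It follows that, for some $j_0$,
\begin{equation}\label{expand}
\E c_3(\Phi_{j_0},\cdot)\ge1\ \text{ on }\Sigma,\qquad\E c_2(\Phi_{j_0},\cdot)\ge1\ \text{ on }\Gamma .
\end{equation}
Indeed, suppose that $\E c_3(\Phi_j,z_j)<1$ for infinitely many $j$. The averages of the laws of $\Phi_iz_j$, $0\le i<j$, then accumulate at a stationary measure with $\int\E c_3\,d\nu\le0$. The same argument applies to $c_2$ on $\Gamma$.

Take $s$ small, $\alpha=bs$ and $\beta=\alpha/(1-s)$. By \eqref{expand} and Taylor's formula, $\Phi=\Phi_{j_0}$ satisfies
\begin{equation}\label{moment}
\E\big(m_\Phi^{-2\alpha}|D\Phi^{-T}\xi|^{-2s}\big)\le1-s\ \text{ on }\Sigma,\qquad\E\,m_\Phi^{-2\beta}\le1-\beta\ \text{ on }\Gamma .
\end{equation}

Step 2: High frequencies. If $f=\varrho^{-\alpha}\theta$, then
\[
\varrho^{-\alpha}(\theta\circ\Phi^{-1})=\mathcal L_\Phi f,\qquad\mathcal L_\Phi f:=(m_\Phi^{-\alpha}f)\circ\Phi^{-1}.
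\]
Extend $X_i$ and $X_i\cdot\nabla\varrho/\varrho$ smoothly to $\R^d$ with compact support. Integrating along the flows extends $\Phi$ and $\log m_\Phi$. By the change of variables formula for pseudodifferential operators, $\E\,\mathcal L_\Phi^*(1-\Delta)^{-s}\mathcal L_\Phi$ is pseudodifferential of order $-2s$. Its principal symbol over $\Ob$ is $\E(m_\Phi^{-2\alpha}|D\Phi^{-T}\xi|^{-2s})$, which is at most $(1-s)|\xi|^{-2s}$. Since $f$ is supported in $\Ob$, G\aa rding's inequality (cf.~\cite[Chapter~II]{Tay}) gives
\[
\E\|\theta\circ\Phi_{j_0}^{-1}\|_*^2\le(1-s/2)\|\theta\|_*^2+C\|\varrho^{-\alpha}\theta\|_{H^{-s-1/2}(\R^d)}^2 .
\]
Let $\mathcal H$ be the space of bounded functions of mean zero, with the inner product of $\|\cdot\|_*$. The last term is a compact quadratic form on the completion of $\mathcal H$. So there is a finite-dimensional subspace $\mathcal F\subset\mathcal H$ such that
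\begin{equation}\label{high}
\E\|\theta\circ\Phi_{j_0}^{-1}\|_*^2\le(1-s/4)\|\theta\|_*^2,\qquad\theta\in\mathcal H,\ \theta\perp\mathcal F .
\end{equation}

Step 3: For each fixed $\theta\in\mathcal H$ we claim that
\begin{equation}\label{low}
\E\|\theta\circ\Phi_j^{-1}\|_*^2\to0 .
\end{equation}
Let $L^2_0$ be the mean-zero subspace of $L^2(\Omega)$, and $\mathcal U_\phi f=f\circ\phi^{-1}$.

We first show that no finite-dimensional subspace $\mathcal V\ne0$ of $L^2_0$ is invariant under all the flows. Otherwise $X_i\cdot\nabla$ maps $\mathcal V$ into itself, and by (S1) and bootstrapping its elements are smooth in $\Omega$. Choose $f$ uniformly on the unit sphere of $\mathcal V$ and $x$ uniformly in $\Omega$, conditioned on $\nabla f(x)\ne0$. The law of $(x,\nabla f(x))$ is invariant under $(x,\xi)\mapsto(\phi(x),D\phi^{-T}\xi)$. Its projection to $\Omega\times\Sph$ is stationary, and gives $c_1$ mean zero by \eqref{cob} with $u=\log|\xi|$. This contradicts Lemma~\ref{lem:entropy}.

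Now let $P=\E\,\mathcal U_\phi\otimes\mathcal U_\phi$ on $L^2_0\otimes L^2_0$. By strict convexity, a vector fixed by $P$ is fixed by all the flows. It is then the kernel of a compact operator $\mathcal K$ commuting with them. The eigenspaces of $\mathcal K^*\mathcal K$ are invariant, so $\mathcal K=0$. Thus $I-P$ has dense range. Since $P$ is the average of the identity and a contraction, $\|P^j(I-P)\|\to0$. Hence $P^j\to0$ strongly, and
\[
\E\,(\theta\circ\Phi_j^{-1},f)^2=\big(P^j(\theta\otimes\theta),f\otimes f\big)\to0,\qquad f\in L^2(\Omega).
\]
The functions $\varrho^{-\alpha}(\theta\circ\Phi_j^{-1})$ are uniformly bounded in $L^2(\Omega)$, and their pairings with bounded functions tend to zero in mean square. Since $L^2(\Omega)$ embeds compactly in $H^{-s}(\R^d)$, \eqref{low} follows.

Step 4: Uniform decay. Let $A_j$ and $B_j$ be the suprema of $(\E\|\theta\circ\Phi_j^{-1}\|_*^2)^{1/2}$ over the unit balls of $\mathcal H$ and $\mathcal F$. Both are finite, and $B_j\to0$ by \eqref{low}. Splitting $\theta$ orthogonally, and using \eqref{high} and independence, we get
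\[
A_{j+j_0}\le(1-s/4)^{1/2}A_j+B_{j+j_0}.
\]
So $A_j\to0$ along multiples of $j_0$. By \eqref{moment}, the same is true of $\sup_\Gamma\E\,m_{\Phi_j}^{-2\beta}$.

Step 5: Perturbation. There are a $C^2$ neighborhood $\mathcal N$ of the identity in $\cD$ and a constant $C_0$ such that
\[
m_\psi^{-1}\le C_0,\qquad\|\theta\circ\psi^{-1}\|_*\le C_0\|\theta\|_*,\qquad\psi\in\mathcal N .
\]
Indeed, $m_\psi^{\pm1}$ is uniformly bounded and Lipschitz. So the adjoint $f\mapsto m_\psi^{-\alpha}(f\circ\psi)$ of $\mathcal L_\psi$ is uniformly bounded on $L^2(\Omega)$ and $H^1(\Omega)$, hence on $H^s(\Omega)$.

Choose $j_*$ such that $C_0^2A_{j_*}^2\le1/4$ and $C_0^{2\beta}\sup_\Gamma\E\,m_{\Phi_{j_*}}^{-2\beta}\le1/4$. The possible values of $\Phi_{j_*}$ form a compact set of smooth maps. Divide it into finitely many small pieces, with probabilities $p_l$, and pick $\phi_l$ in the $l$th piece. If the pieces and $\eta_0$ are small, then $\psi_l\circ\Phi^{-1}\in\mathcal N$ for every $\Phi$ in the $l$th piece.

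For $\theta$ of mean zero, the left side of \eqref{contr} is then at most $\frac14\|\theta\|_*^2$. The general case follows by subtracting the mean. Likewise $\sum_lp_lm_{\psi_l}^{-2\beta}\le C_0^{2\beta}\E\,m_{\Phi_{j_*}}^{-2\beta}$, which by continuity is at most $1/2$ near $\Gamma$. This is \eqref{escape}.
\end{proof}

\section{Construction of the Boundary Pulses}\label{sec:pulse}

For $\omega>0$ and complex $g\in\cG$, define the drift
\[
Y(\omega,g)=-\frac1{2\omega}\,[\re N_{i\omega}g,\ \im N_{i\omega}g]\in\cX .
\]
This is the classical Stokes drift of the periodic flow $\re(e^{i\omega t}N_{i\omega}g)$. It is quadratic in $g$, so a nonnegative multiple of a drift is a drift.

\begin{lemma}\label{lem:drift}
For every $\Gamma_c$, the drifts form a stirring family.
\end{lemma}

\begin{proof}
For real $g_1,g_2\in\cG$, Lemma~\ref{lem:hf} gives
\[
2\omega\,Y\big(\omega,i\omega(g_1-ig_2)\big)\to[\nabla q_{g_1},\nabla q_{g_2}]\qquad(\omega\to\infty)
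\]
in $C^\infty_{\rm loc}(\Omega)$. Off the supports of $g_1$ and $g_2$, the traces converge smoothly to $[\nabla_\Gamma q_{g_1},\nabla_\Gamma q_{g_2}]$. Exchanging $g_1$ and $g_2$ changes the sign of the limit. It is therefore enough to check that these brackets span the spaces in Definition~\ref{def:stir}.

At an interior point, Lemma~\ref{lem:runge}(i) lets us replace $q_{g_1},q_{g_2}$ by harmonic polynomials. We have $[\nabla x_1,\nabla q]=\nabla\partial_1q$, and every harmonic polynomial equals $\partial_1q$ for some harmonic polynomial $q$. So we obtain every value $X(x)$ together with every symmetric traceless $DX(x)$. This gives (S1) and (S3).

For $x\in\Gamma$, choose $\Gamma'$ with $x\notin\overline{\Gamma'}$, and take geodesic normal coordinates $y$ on $\Gamma$ at $x$. By Lemma~\ref{lem:runge}(ii) we may use arbitrary functions of $y$. Now
\[
[\nabla_\Gamma y_i,\nabla_\Gamma(y_i^2/2)]=\partial_{y_i}+O(|y|),\qquad[\nabla_\Gamma y_1,\nabla_\Gamma(y_1^3/6)]=y_1\partial_{y_1}+O(|y|^2),
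\]
which gives (S2).
\end{proof}

The sharp cost estimate requires fields that depend linearly on the control. The next lemma is used only in Section~\ref{sec:cost}.

\begin{lemma}\label{lem:steady}
If $\Gamma_c=\Gamma$, the steady flows $N_0g$ with real $g\in\cG$ form a stirring family.
\end{lemma}

\begin{proof}
These flows form the linear space of all smooth steady Stokes flows tangent to $\Gamma$. Their tangential boundary values are arbitrary, so (S2) holds.

Step 1: Proof of (S1). Suppose that $0\in\Omega$ and that $e\cdot X(0)=0$ for some $e\ne0$ and all such flows $X$. The fundamental solution of the Stokes system is
\[
E=\frac1{4\pi}\Big(-I\log|x|+\frac{x\otimes x}{|x|^2}\Big)\ \ (d=2),\qquad E=\frac1{8\pi}\Big(\frac I{|x|}+\frac{x\otimes x}{|x|^3}\Big)\ \ (d=3).
\]
Let $R$ be the smooth Stokes flow for which $w=Ee+R$ vanishes on $\Gamma$. On $\Gamma$ the vector $\partial_nw$ is tangential, and Green's formula gives $e\cdot X(0)=-\langle\partial_nw,X\rangle$. Hence $\nabla w=0$ on $\Gamma$, and $\tilde w=(x\cdot\nabla)w+(d-2)w$ vanishes on $\Gamma$. By the scaling of $E$,
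\[
\tilde w=(x\cdot\nabla)R-\frac e{4\pi}\ \ (d=2),\qquad\tilde w=(x\cdot\nabla)R+R\ \ (d=3).
\]
In both cases $\tilde w$ is a smooth Stokes flow, so $\tilde w=0$. For $d=2$, evaluation at $0$ gives $e=0$. For $d=3$, the function $t\mapsto tR(tx)$ is constant for small $x$. So $R=0$ near $0$, and in $\Omega$ by analyticity. Then $Ee=0$ on $\Gamma$, although $e\cdot Ee>0$. Both cases are contradictory.

Step 2: The half-space $H=\{y_d>0\}$. For a horizontal unit vector $e$ and $\sigma>0$, the stream function $\Psi=y_d\,e^{\sigma(ie\cdot y-y_d)}$ defines the decaying Stokes flow $(\partial_d\Psi)e-(\partial_e\Psi)e_d$. Its boundary value is $e^{i\sigma e\cdot y}e$. Taking real combinations over $\sigma$, we obtain $\Psi=y_dq$, where the harmonic function $q$ of $(e\cdot y,y_d)$ has an arbitrary harmonic $2$-jet at the point $e_d$.

The map from this jet to $(\nabla\Psi,\nabla^2\Psi)(e_d)$ is a linear map between five-dimensional spaces. It is injective: if the image vanishes, then $0=\Delta(\Psi/y_d)=2\Psi$ at $e_d$, so the jet of $q$ vanishes. Thus all velocities and all traceless gradients in the plane of $e$ and $e_d$ occur. Varying $e$, we obtain at $e_d$ all velocities together with all symmetric traceless gradients.

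Now let $b\in C_c^\infty(\partial H)$ be horizontal. There is a unique Stokes flow $X_b$ in $H$ with boundary value $b$ and finite Dirichlet integral (cf.~\cite[Section~IV.3]{Gal}). It is the Fourier superposition of decaying flows. If a linear functional of the $1$-jet at $e_d$ annihilates every $X_b$, its Fourier multiplier vanishes, so it annihilates the flows above. Hence finitely many $X_b$ satisfy (S3) at $e_d$.

Step 3: Proof of (S3). Write $\Omega$ near a boundary point as $\{x_d>f(x')\}$, with $f(0)=0$ and $\nabla f(0)=0$. Extend $b$ to a compactly supported divergence-free field on $\overline H$. Push it forward by the volume-preserving map $y\mapsto(y',y_d+f(ry')/r)$. For small $r$ this gives a divergence-free field $b_r$ on $\Omega/r$, tangent to the boundary.

Let $X_r$ be the Stokes flow in $\Omega/r$ with the boundary values of $b_r$. Then $\|\nabla X_r\|_{L^2}\le\|\nabla b_r\|_{L^2}\le C$. The zero extensions of $X_r-b_r$ are bounded in $H^1_{\rm loc}(\R^d)$, and their weak limits vanish outside $H$. By uniqueness and interior regularity, $X_r\to X_b$ in $C^\infty_{\rm loc}(H)$. The condition in (S3) is open and invariant under dilation. So the flows $X_r(\cdot/r)$ satisfy it at $x_0=re_d$ for small $r$.
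\end{proof}

Fix a finite stirring family consisting either of drifts or of steady flows, and apply Theorem~\ref{thm:contr}. Let $h>0$ be small and let $\chi\in C_c^\infty(0,1)$ be real. To a field $X$ we assign the following control on $[0,\tau_h]$:
\begin{align*}
X&=Y(\omega,g):&&h\chi(t/\tau_h)\re(e^{i\omega t}g),&&\tau_h=h^{-2},&&\textstyle\int\chi^2=1;\\
X&=N_0g:&&h\chi(t/\tau_h)\,g,&&\tau_h=h^{-1},&&\textstyle\int\chi=1 .
\end{align*}
The \emph{pulse} $G_l$ is the concatenation of the controls assigned to the $j_*$ fields $tX_i$ that make up $\phi_l$. It has length $\tau=j_*\tau_h$ and amplitude $O(h)$. All pulses take values in one finite-dimensional subspace of $\cG$, independent of $h$.

\begin{lemma}\label{lem:pulse}
Apply a pulse or the zero control on each interval $[i\tau,(i+1)\tau]$ with $i<j$, and apply $G_l$ on $I=[j\tau,(j+1)\tau]$. Assume that
\begin{equation}\label{wait}
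\|e^{-tA}v_0\|_{C^3}\le h/\tau_h\qquad\text{for }t\ge j\tau .
\end{equation}
For small $h$, the flow map $\psi_l$ of $v$ across $I$ satisfies $\|\psi_l-\phi_l\|_{C^2}\le Ch$, and $\|v\|_{C^3}\le Ch$ on $I$. The constant is independent of $h$, $j$, $v_0$ and the earlier pulses.
\end{lemma}

\begin{proof}
By \eqref{fourier} and the bound on $\partial_\lambda N_\lambda g$, the response from rest to $h\chi(t/\tau_h)e^{i\omega t}g$ is
\[
\frac{he^{i\omega t}}{2\pi}\int_\R\hat\chi(\sigma)e^{i\sigma t/\tau_h}N_{i\omega+i\sigma/\tau_h}g\,d\sigma=h\chi(t/\tau_h)e^{i\omega t}N_{i\omega}g+O(h/\tau_h)
\]
in $C^3$, uniformly in $t$. This includes the case $\omega=0$. The control vanishes for $t\ge\tau_h-1$. So by \eqref{free} the response is $O(he^{-c(t-\tau_h)}/\tau_h)$ in $C^3$ for $t\ge\tau_h$. The tails of all earlier controls therefore add up to $O(h/\tau_h)$.

After a shift of time, on each of the $j_*$ subintervals of $I$ we thus have
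\[
v=h\chi(t/\tau_h)V(t)+O(h/\tau_h)\ \text{ in }C^3,\qquad V(t)=\re(e^{i\omega t}N_{i\omega}g).
\]
In the steady case, Gronwall's inequality shows that the flow across the subinterval is $\exp(N_0g)+O(h)$ in $C^2$.

In the oscillatory case we use the usual averaging transformation. Write $N_{i\omega}g=V_1+iV_2$ and
\[
W=\frac{V_1\sin\omega t+V_2\cos\omega t}{\omega},\qquad Z=h\chi(h^2t)W(t).
\]
Then $\partial_tW=V$, $[W,V]=-[V_1,V_2]/\omega$, and $v=\partial_tZ+O(h^3)$. Let $\Psi_t=\exp(Z(t))\in\cD$. It is the identity at both ends of the subinterval, and $\Psi_t={\rm id}+Z+\frac12(Z\cdot\nabla)Z+O(h^3)$, together with its derivatives. In the variable $\Psi_t^{-1}(x)$ the velocity is
\[
(D\Psi_t)^{-1}(v\circ\Psi_t-\partial_t\Psi_t)=\tfrac12[Z,\partial_tZ]+O(h^3)=h^2\chi(h^2t)^2\,Y(\omega,g)+O(h^3)
\]
in $C^2$. Its flow across $[0,h^{-2}]$ is $\exp(Y(\omega,g))+O(h)$ in $C^2$. Composing the $j_*$ maps completes the proof.
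\end{proof}

\section{Exponential Mixing Uniformly in the Diffusivity}\label{sec:mix}

\begin{thm}\label{thm:mix}
Let $\Gamma_c\subset\Gamma$ be any nonempty open set and let $a>0$. There are $\tau,c>0$, probabilities $p_1,\dots,p_M$, and tangential pulses $G_1,\dots,G_M\in C_c^\infty((0,\tau)\times\Gamma_c)$ with $|G_l|\le a$, taking values in a finite-dimensional subspace of $\cG$, such that the following holds.

Let $v_0\in V^1_n(\Omega)$, and let $g$ be a concatenation of independent pulses with law $(p_l)$. Almost surely there is a constant $C$ such that, for all $t\ge0$ and all $\theta_0$ of mean zero, the solution of \eqref{scalar}--\eqref{ini} satisfies
\begin{align}
\|\theta(t)\|_{-1}&\le Ce^{-ct}\|\theta_0\|_{H^1}&&\text{for all }\epsilon\in[0,1],\label{mix}\\
\|\theta(t)\|&\le C\epsilon^{-1/2}e^{-ct}\|\theta_0\|&&\text{for all }\epsilon\in(0,1].\label{diss}
\end{align}
\end{thm}

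We use the pulses built from drifts. Fix $h$ so small that $|G_l|\le a$ and that $Ch\le\eta_0$ in Lemma~\ref{lem:pulse}. Let $t_0\ge1$ be a multiple of $\tau$ beyond which \eqref{wait} holds, and put $t_j=t_0+j\tau$. Conditionally on the past, the flow map across $[t_j,t_{j+1}]$ satisfies \eqref{contr} and \eqref{escape}.

\begin{lemma}\label{lem:mean}
For all $\epsilon\in[0,1]$ and all bounded $\theta$ of mean zero,
\[
\E\|S_\epsilon(t_j,t_0)\theta\|_{-1}^2\le Ce^{-cj}\|\theta\|_{L^\infty}^2,
\]
with $C,c$ independent of $\epsilon$ and $v_0$.
\end{lemma}

\begin{proof}
For $\epsilon=0$, iterate \eqref{contr} and use \eqref{star}. For $\epsilon$ bounded away from zero, use the energy identity and Poincar\'e's inequality. It remains to treat small $\delta=\sqrt\epsilon>0$.

Consider one interval, shifted to $[0,\tau]$, and let $\E$ be the expectation conditional on the past. Write $\theta$ and $\theta'$ for the states at its ends, $\theta(t)$ for the solution, $\varphi_t$ for the flow, and $\psi=\varphi_\tau$. Primes will denote quantities computed from $\theta'$. The maps $\varphi_t$ are uniformly bi-Lipschitz, so $\varrho\circ\varphi_t$ is comparable to $\varrho$.

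For a large constant $K\ge1$, with $K\delta\le1$, put $w=(\varrho+K\delta)^{-2\beta}$ and $\|f\|_w^2=\int wf^2$. Let $\zeta$ be the indicator function of $\{\varrho>\delta\}$. We follow the three quantities
\[
y_0=\|\theta\|^2,\qquad y=\|\theta\|_w^2,\qquad z=\delta^{-2s}\|\zeta\theta\|_*^2,
\]
and the dissipations
\[
D=\epsilon\int_0^\tau\|\nabla\theta(t)\|^2dt,\qquad D_w=\epsilon\int_0^\tau\|\nabla\theta(t)\|_w^2\,dt .
\]
Note that $y_0'=y_0-2D$ and $y_0\le Cy$. Until $K$ is fixed, constants do not depend on it.

Step 1: Energy estimates. The transported weight $W(t)=w\circ\psi\circ\varphi_t^{-1}$ is comparable to $w$, and $\delta|\nabla W|\le CW/K$. We have
\begin{equation}\label{wen}
\frac d{dt}\int W\theta(t)^2=-2\epsilon\int W|\nabla\theta(t)|^2-2\epsilon\int\theta(t)\nabla\theta(t)\cdot\nabla W .
\end{equation}
The inequalities of Young and Gronwall give $\|\theta(t)\|_w^2\le Cy$ and
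\begin{equation}\label{wen2}
y'+cD_w\le\int(w\circ\psi)\theta^2+CK^{-2}y .
\end{equation}
For every $f\in H^1(\Omega)$ we also have
\begin{equation}\label{pair}
\frac d{dt}\int W\theta(t)\,(f\circ\varphi_t^{-1})=-\epsilon\int\nabla\theta(t)\cdot\nabla\big(W\,(f\circ\varphi_t^{-1})\big).
\end{equation}
Choose $t_*$ with $\epsilon\|\nabla\theta(t_*)\|_w^2\le D_w/\tau$, and let $f=\theta(t_*)\circ\varphi_{t_*}$. Then $\delta^2\|\nabla f\|_w^2\le CD_w$. Integrate the identity $(\theta-f)^2=(\theta^2-f^2)+2(f-\theta)f$ against $W(0)$. By \eqref{wen} and \eqref{pair}, integrated over $[0,t_*]$, both terms on the right are at most $C(D_w+K^{-2}y)$. Thus
\begin{equation}\label{near}
\|\theta-f\|_w^2+\delta^2\|\nabla f\|_w^2\le C(D_w+K^{-2}y).
\end{equation}
The same argument with $W=1$ gives $f_0$ of mean zero such that
\begin{equation}\label{near0}
\|f_0\|^2\le y_0,\qquad\|\theta-f_0\|^2+\delta^2\|\nabla f_0\|^2\le CD .
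\end{equation}
Finally, \eqref{pair} with $W=1$ and arbitrary $f$ gives
\begin{equation}\label{err}
\|\theta'-\theta\circ\psi^{-1}\|_{-1}\le C\delta\sqrt D .
\end{equation}

Step 2: Escape from the wall. On $\{\varrho<2\delta\}$ the weight $w$ is comparable to a constant. Integration along normals therefore gives
\[
\int_{\varrho<\delta}wf^2\le C\int_{\delta<\varrho<2\delta}wf^2+C\delta^2\|\nabla f\|_w^2 .
\]
Combine this with \eqref{near} and absorb the term $K^{-2}y$. For large $K$ we get
\begin{equation}\label{layer}
y\le C\big(\|\zeta\theta\|_w^2+D_w\big).
\end{equation}
Next, $w=F(\varrho^{-2\beta})$, where $F(u)=(u^{-1/(2\beta)}+K\delta)^{-2\beta}$ is increasing and concave. By Jensen's inequality and \eqref{escape}, on $\{\varrho\le r_0\}$,
\[
\E\,w\circ\psi\le(2\varrho+K\delta)^{-2\beta}\le(1-cK^{-1}\zeta)\,w .
\]
Elsewhere $w\circ\psi\le C$. Now \eqref{wen2} and \eqref{layer} give $\E y'\le(1-cK^{-1}+CK^{-2})y+Cy_0$. We fix $K$ large and conclude that
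\begin{equation}\label{yineq}
\E y'\le(1-c)y+Cy_0 .
\end{equation}

Step 3: The weighted mix-norm. Let
\[
e=\zeta\theta'-(\zeta\theta)\circ\psi^{-1}=(\theta'-\theta\circ\psi^{-1})-(1-\zeta)\theta'+((1-\zeta)\theta)\circ\psi^{-1}.
\]
It is supported in $\{\varrho\ge c\delta\}$, so $\|\varrho^{-\beta}e\|^2\le Cy$. The last two terms are supported in $\{\varrho\le C\delta\}$ and have $L^2$ norm at most $C\delta^\beta\sqrt y$. By Hardy's inequality and \eqref{err}, $\|e\|_{H^{-1}}^2\le C\delta^2(D+\delta^{2\beta}y)$. Hence \eqref{interp} yields
\[
\delta^{-2s}\|e\|_*^2\le Cy^{1-s}(D+\delta^{2\beta}y)^s .
\]
Since $\theta$ has mean zero, $|\int\zeta\theta|^2\le C\delta y$. Apply \eqref{contr} to $\zeta\theta$ and use Young's inequality. For every $\eta>0$ and all sufficiently small $\delta$,
\begin{equation}\label{zineq}
\E z'\le\tfrac34z+\eta y+C_\eta\E D .
\end{equation}

Step 4: A Lyapunov functional. Write $y_0=(\theta,\theta-f_0)+((1-\zeta)\theta,f_0)+(\zeta\theta,f_0)$. By \eqref{star}, \eqref{near0} and the inequality $\|f_0\|_{H^s}\le C\|f_0\|^{1-s}\|\nabla f_0\|^s$,
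\[
y_0\le C\sqrt{y_0D}+C\delta^\beta\sqrt{y\,y_0}+C\sqrt z\,y_0^{(1-s)/2}D^{s/2}.
\]
Thus $y_0\le\eta(z+y)+C_\eta D$ for small $\delta$. Insert this in \eqref{yineq}, add \eqref{zineq}, and fix $\eta$ small. For some $C_1>0$,
\[
\E(z'+y')\le(1-c)(z+y)+2C_1\E D .
\]
So $\mathcal E=z+y+C_1y_0$ satisfies $\E\mathcal E'\le\mathcal E-c(z+y)\le(1-c')\mathcal E$, with $c'>0$ independent of $\delta$. By \eqref{star} and $s<\beta<1/2$,
\[
c\|\theta\|_{-1}^2\le\delta^{2s}\mathcal E\le C\|\theta\|_{L^\infty}^2 .
\]
Iterating over the intervals completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mix}]
Let $b_j(\epsilon)$ be the norm of $S_\epsilon(t_j,t_0)$ from the mean-zero subspace of $H^1$ to $(H^1)'$. We pass from means to almost sure bounds as in \cite{BBP1,DKK}, and add a net in $\epsilon$.

The Neumann operator $I-\Delta$ has at most $CR^3$ eigenvalues below $R^2$. By the embedding $H^2\subset L^\infty$, the corresponding normalized eigenfunctions are bounded by $CR^2$. For a function in the unit ball of $H^1$, the remaining modes have $L^2$ norm at most $R^{-1}$. Lemma~\ref{lem:mean} therefore gives $\E b_j(\epsilon)\le CR^5e^{-cj}+R^{-1}$. Optimizing in $R$, we find $\sigma\in(0,1)$ with
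\[
\E b_j(\epsilon)\le Ce^{-3\sigma j},\qquad\epsilon\in[0,1].
\]

By the second bound in \eqref{epsdiff}, $|b_j(\epsilon)-b_j(0)|\le Ce^{-j}$ for $\epsilon\le e^{-C_2j}$, if $C_2$ is large. On $[e^{-C_2j},1]$ take a net of mesh $e^{-\sigma j}$ in $\log\epsilon$. It has at most $Cje^{\sigma j}$ points. By the first bound in \eqref{epsdiff}, $b_j$ varies by at most $Ce^{-\sigma j}$ between neighboring points. Hence
\[
\E\sup_{\epsilon\in[0,1]}b_j(\epsilon)\le Cje^{-2\sigma j}+Ce^{-\sigma j},
\]
and $\sum_je^{\sigma j/2}\sup_\epsilon b_j(\epsilon)$ is almost surely finite.

The solution operators are uniformly bounded on $H^1$ and $(H^1)'$ within $[0,t_0]$ and within each $[t_j,t_{j+1}]$. This proves \eqref{mix}, and the same bound for $S_\epsilon(t,1)$. For $t\ge1$, we apply \eqref{smooth} on $[0,1]$ and on $[t-1,t]$ to obtain
\[
\|\theta(t)\|^2\le\|\theta(t)\|_{-1}\|\theta(t)\|_{H^1}\le C\epsilon^{-1}e^{-ct}\|\theta_0\|^2 .
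\]
After halving $c$ this is \eqref{diss}, which is trivial for $t\le1$.
\end{proof}

\begin{remark}\label{rem:feedback}
For $\epsilon=0$ and a given bounded $\theta_0$ of mean zero, randomness can be replaced by feedback. At time $t_j$, choose the pulse that makes $\|\theta(t_{j+1})\|_*$ smallest. A minimum does not exceed an average, so \eqref{contr} and \eqref{star} give $\|\theta(t_j)\|_{-1}^2\le C2^{-j}\|\theta_0\|_{L^\infty}^2$. The constant does not depend on $h$, and the argument applies to both kinds of pulses.
\end{remark}

\section{The Optimal Value of $(P)$}\label{sec:cost}

In this section $\epsilon=0$. For $g\in U$ the velocity lies in $L^2(0,T;V^1_n(\Omega))$, and $\theta$ is transported by its measure-preserving flow in the sense of \cite{DL}. A minimizer of $(P)$ exists by \cite{Hu20}. The lower bound below is the argument of Crippa and De Lellis \cite{CDL}, which we include in the form we need.

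\begin{lemma}\label{lem:lower}
Let $0\ne\theta_0\in L^\infty(\Omega)$. There are $c,C>0$ such that, for all $T>0$ and $g\in U$,
\[
\|\theta(T)\|_{-1}\ge c\exp\big(-C\sqrt T\,\|g\|_U\big).
\]
In particular, bounded controls cannot mix faster than exponentially.
\end{lemma}

\begin{proof}
The energy estimate and the decay of $e^{-tA}v_0$ give
\[
\Lambda:=1+\int_0^T\|v\|_{H^1}dt\le C\big(1+\sqrt T\|g\|_U\big).
\]
Write $\theta=\theta(T)=\theta_0\circ\Phi$, where $\Phi$ is the backward flow. For almost all $x,y$ we have $|v(x)-v(y)|\le|x-y|(H(x)+H(y))$, where $H$ is a multiple of the maximal function of the gradient of an extension of $v$. In particular $\|H\|\le C\|v\|_{H^1}$.

The measure $d\pi=r^{-d}1_{|x-y|<r}\,dx\,dy$ on $\Omega\times\Omega$ has marginals bounded by $C\,dx$. Integrating along trajectories, we obtain
\[
\int\log^+\frac{|\Phi(x)-\Phi(y)|}{|x-y|}\,d\pi\le C\Lambda .
\]
Thus $|\Phi(x)-\Phi(y)|\le re^{K\Lambda}$ outside a set of $\pi$-measure $C/K$. For any Lipschitz function $f$,
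\[
\int|\theta(x)-\theta(y)|^2d\pi\le C\|\theta_0-f\|^2+CK^{-1}\|f\|_{L^\infty}^2+C\,{\rm Lip}(f)^2r^2e^{2K\Lambda}.
\]
Choose $f$, then $K$, and then $r=ce^{-K\Lambda}$, so that the right side is a small fixed multiple of $\|\theta_0\|^2$. Let $\theta_r$ be the mollification of $\theta$ at scale $r$, with the kernel normalized to have mass one in $\Omega$. Then $\|\theta_r-\theta\|\le\frac12\|\theta_0\|$ and $\|\theta_r\|_{H^1}\le C\|\theta_0\|/r$. Hence $\|\theta\|_{-1}\ge(\theta,\theta_r)/\|\theta_r\|_{H^1}\ge cr\|\theta_0\|$.
\end{proof}

\begin{thm}\label{thm:cost}
Let $\Gamma_c=\Gamma$, and let $\theta_0\in L^\infty(\Omega)$ be nonzero with mean zero. There is $C>1$, depending only on $\Omega,k,\theta_0,v_0$, with the following properties.

(i) If $0<\zeta\le1/C$ and $T\ge C\log(1/\zeta)$, then
\[
\frac{\log^2(1/\zeta)}{CT}\le\inf\big\{\|g\|_U^2:\ \|\theta(T)\|_{-1}\le\zeta\big\}\le\frac{C\log^2(1/\zeta)}T .
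\]

(ii) If $1\le\log(T/\gamma)\le T/C$, then
\[
\frac1C\,\frac\gamma T\log^2\frac T\gamma\le\min_UJ\le C\,\frac\gamma T\log^2\frac T\gamma .
\]
\end{thm}

\begin{proof}
We use the pulses built from steady flows. Given an integer $j\ge2$, set $h=jj_*/T$, so that $T=j\tau$. If $T/j$ is large, then $h$ is small enough for Lemma~\ref{lem:pulse} to give $\|\psi_l-\phi_l\|_{C^2}\le\eta_0$. Moreover \eqref{wait} holds for $t\ge\tau$, by \eqref{free}. Apply no control on $[0,\tau]$, and then the rule of Remark~\ref{rem:feedback}. This produces a control with
\[
\|\theta(T)\|_{-1}^2\le C2^{-j},\qquad\|g\|_U^2\le Ch^2T\le Cj^2/T .
\]
Taking $j$ proportional to $\log(1/\zeta)$ proves the upper bound in (i). The lower bound follows from Lemma~\ref{lem:lower}.

For (ii), let $L=\log(T/\gamma)$. The choice $j=\lceil2L\rceil$ gives
\[
J(g)\le Ce^{-L}+C\gamma L^2/T\le C\gamma L^2/T .
\]
Conversely, by Lemma~\ref{lem:lower}, every $g\in U$ satisfies
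\[
J(g)\ge c\exp\big(-C_1\sqrt T\|g\|_U\big)+\frac\gamma2\|g\|_U^2 .
\]
If $C_1\sqrt T\|g\|_U\ge L/2$, the second term is at least $c\gamma L^2/T$. Otherwise the first term is at least $ce^{-L/2}\ge c'L^2e^{-L}=c'\gamma L^2/T$. This completes the proof.
\end{proof}

\section{Conclusions}

Tangential forcing on any part of a slip wall reaches, up to closure, every state that incompressibility allows. It also mixes exponentially with finitely many weak actuators, whatever the diffusivity. When the whole wall is actuated, a sampled feedback over finitely many pulses attains the minimum of $(P)$ up to a constant factor for long horizons.

Some questions remain open. Our rates come from compactness arguments and are not explicit. For fixed $T$, Theorem~\ref{thm:reach} shows that the minimum of $(P)$ tends to zero with $\gamma$ for mean-zero data, but we do not determine its order in that regime. Navier--Stokes flows and time-periodic controls are not treated here.

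\begin{thebibliography}{99}

\bibitem{ADN} S. Agmon, A. Douglis, L. Nirenberg, Estimates near the boundary for solutions of elliptic partial differential equations satisfying general boundary conditions II, Comm. Pure Appl. Math. 17 (1964).

\bibitem{ACF} A. Agresti, W. Cooperman, P. Flynn, Stability of negative-regularity mixing and applications to stochastic fluids, arXiv:2611.03519.

\bibitem{ACM} G. Alberti, G. Crippa, A. L. Mazzucato, Exponential self-similar mixing by incompressible flows, J. Amer. Math. Soc. 32 (2019).

\bibitem{Bax} P. H. Baxendale, Lyapunov exponents and relative entropy for a stochastic flow of diffeomorphisms, Probab. Theory Related Fields 81 (1989).

\bibitem{BBP1} J. Bedrossian, A. Blumenthal, S. Punshon-Smith, Almost-sure exponential mixing of passive scalars by the stochastic Navier--Stokes equations, Ann. Probab. 50 (2022).

\bibitem{BBP2} J. Bedrossian, A. Blumenthal, S. Punshon-Smith, Almost-sure enhanced dissipation and uniform-in-diffusivity exponential mixing for advection-diffusion by stochastic Navier--Stokes, Probab. Theory Related Fields 179 (2021).

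\bibitem{BFP} J. Bedrossian, P. Flynn, S. Punshon-Smith, Negative regularity mixing for random volume preserving diffeomorphisms, arXiv:2410.19251.

\bibitem{BdV} H. Beir\~ao da Veiga, Regularity for Stokes and generalized Stokes systems under nonhomogeneous slip-type boundary conditions, Adv. Differential Equations 9 (2004).

\bibitem{BCG} A. Blumenthal, M. Coti Zelati, R. S. Gvalani, Exponential mixing for random dynamical systems and an example of Pierrehumbert, Ann. Probab. 51 (2023).

\bibitem{CR} W. Cooperman, K. Rowan, Exponential scalar mixing for the 2D Navier--Stokes equations with degenerate stochastic forcing, Invent. Math. 243 (2026).

\bibitem{CDL} G. Crippa, C. De Lellis, Estimates and regularity results for the DiPerna--Lions flow, J. Reine Angew. Math. 616 (2008).

\bibitem{DD} J. DeWitt, D. Dolgopyat, Conservative coexpanding on average diffeomorphisms, arXiv:2503.06855.

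\bibitem{DL} R. J. DiPerna, P.-L. Lions, Ordinary differential equations, transport theory and Sobolev spaces, Invent. Math. 98 (1989).

\bibitem{EZ} T. M. Elgindi, A. Zlato\v s, Universal mixers in all dimensions, Adv. Math. 356 (2019).

\bibitem{Fur} H. Furstenberg, Noncommuting random products, Trans. Amer. Math. Soc. 108 (1963).

\bibitem{Gal} G. P. Galdi, An Introduction to the Mathematical Theory of the Navier--Stokes Equations, 2nd ed., Springer, 2011.

\bibitem{GH1} O. Glass, T. Horsin, Approximate Lagrangian controllability for the 2-D Euler equation. Application to the control of the shape of vortex patches, J. Math. Pures Appl. 93 (2010).

\bibitem{GH2} O. Glass, T. Horsin, Lagrangian controllability at low Reynolds number, arXiv:1602.03045.

\bibitem{Gou} E. Gouillart, N. Kuncio, O. Dauchot, B. Dubrulle, S. Roux, J.-L. Thiffeault, Walls inhibit chaotic mixing, Phys. Rev. Lett. 99 (2007).

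\bibitem{Hu18} W. Hu, Boundary control for optimal mixing by Stokes flows, Appl. Math. Optim. 78 (2018).

\bibitem{Hu20} W. Hu, An approximating control design for optimal mixing by Stokes flows, Appl. Math. Optim. 82 (2020); arXiv:1711.07052.

\bibitem{HLZZ} W. Hu, Z. Li, Y. Zhang, E. Zuazua, A structure-preserving numerical scheme for optimal control and design of mixing in incompressible flows, arXiv:2601.06294.

\bibitem{HW} W. Hu, J. Wu, Boundary control for optimal mixing via Navier--Stokes flows, SIAM J. Control Optim. 56 (2018).

\bibitem{Kinra} K. Kinra, Boundary control for optimal mixing by two-dimensional second-grade fluids, arXiv:2609.09946.

\bibitem{KNRT} K. Koike, V. Nersesyan, M. Rissel, M. Tucsnak, Relaxation enhancement by controlling incompressible fluid flows, arXiv:2506.22233.

\bibitem{Lax} P. D. Lax, Approximation of measure preserving transformations, Comm. Pure Appl. Math. 24 (1971).

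\bibitem{LSZ} J. Liao, F. Sueur, P. Zhang, Smooth controllability of the Navier--Stokes equation with Navier conditions. Application to Lagrangian controllability, arXiv:2004.04358.

\bibitem{LM} J.-L. Lions, E. Magenes, Non-Homogeneous Boundary Value Problems and Applications I, Springer, 1972.

\bibitem{DKK} D. Dolgopyat, V. Kaloshin, L. Koralov, Sample path properties of the stochastic flows, Ann. Probab. 32 (2004).

\bibitem{Tay} M. E. Taylor, Pseudodifferential Operators, Princeton University Press, 1981.

\bibitem{YZ} Y. Yao, A. Zlato\v s, Mixing and un-mixing by incompressible flows, J. Eur. Math. Soc. 19 (2017).

\bibitem{ZHW} X. Zheng, W. Hu, J. Wu, Numerical algorithms and simulations of boundary dynamic control for optimal mixing in unsteady Stokes flows, arXiv:2306.10690.

\end{thebibliography}

\end{document}
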